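\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}
\advance\hoffset-20mm \advance\textwidth40mm

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{exa}[thm]{Example}

\newcommand{\kk}{{\mathbf k}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ga}{{\mathbb G}_{\mathrm a}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
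\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Free products of one-parameter unipotent groups]{Free products of one-parameter unipotent groups acting on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Arzhantsev and Zaidenberg, a group of automorphisms of a complex affine surface generated by finitely many $\Ga$-subgroups is a metabelian unipotent algebraic group, unless it contains a nonabelian free subgroup. We prove a stronger alternative in every dimension. Let $G$ be generated by finitely many $\Ga$-subgroups acting on an affine variety in characteristic zero. Then either $G$ is an algebraic group, or one of these subgroups and a conjugate of it generate the free product $\Ga*\Ga$. This fails in positive characteristic. We also show that any two algebraic groups of automorphisms of a flexible affine variety of dimension at least two have conjugates which generate their free product.
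\end{abstract}

\maketitle

{\renewcommand{\thefootnote}{}\footnotetext{2020 \textit{Mathematics Subject Classification:} 14R20, 14J50, 14L30, 14C17, 20E06.\\
\textit{Key words:} affine variety, one-parameter subgroup, free product, Tits alternative, degree growth.}}

{\footnotesize\tableofcontents}

\section*{Introduction}

We work over an algebraically closed field $\kk$ of characteristic zero, and our varieties are irreducible. A \emph{$\Ga$-subgroup} of $\Aut(X)$ is the image of an effective regular action of the additive group on a variety $X$.

Consider a group $G$ generated by finitely many $\Ga$-subgroups. If $G$ is a linear algebraic group, then its Levi subgroup is semisimple. So either $G$ is unipotent, or it contains $\SL_2(\kk)$ or $\PGL_2(\kk)$, and hence a nonabelian free group. This is the simplest instance of the Tits alternative~\cite{Tit72}. In general $G$ is infinite-dimensional. Arzhantsev and Zaidenberg obtained an alternative of this kind for groups generated by root subgroups on a toric affine variety~\cite{AZ22}, and then for surfaces.

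\begin{thm}[{\cite[Theorem~0.2]{AZ23}}]\label{thm:AZ}
A group of automorphisms of a complex affine surface which is generated by finitely many $\Ga$-subgroups and has no nonabelian free subgroup is a metabelian unipotent algebraic group.
\end{thm}

They conjectured that the same holds in all dimensions and characteristics, with the word ``metabelian'' removed. Kraft and Zaidenberg showed that for affine $X$ the group $G$ is algebraic as soon as it is solvable~\cite[Theorem~B]{KZ24}. Cantat, Kraft, Regeta and van Santen extended this to irreducible families of automorphisms in any characteristic~\cite[Theorem~A]{CKRS26}, and Belabbas proved a counterpart for Lie algebras~\cite[Theorem~D]{Bel26}. In this way the conjecture follows inside any group which satisfies the Tits alternative, such as the tame automorphism group of $\A^3$; see the last section of~\cite{AZ23}.

A free subgroup, however, does not distinguish $\SL_2(\kk)$ from an infinite-dimensional group, and it ignores the algebraic structure of the generators. Its natural substitute is the free product of two $\Ga$-subgroups. The standard example is generated by
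\[(x,y)\mapsto(x+ty^2,y)\quad\text{and}\quad(x,y)\mapsto(x,y+tx^2),\qquad t\in\kk.\]
Our main result says that such a free product is the only obstruction to algebraicity.

\begin{thm}\label{thm:main}
Let $X$ be an affine variety of any dimension, and let $G\subset\Aut(X)$ be generated by $\Ga$-subgroups $U_1,\ldots,U_s$. Then exactly one of the following holds:
\begin{enumerate}
\item $G$ is an affine algebraic group;
\item $\langle U_i,\,gU_ig^{-1}\rangle=U_i*gU_ig^{-1}\cong\Ga*\Ga$ for some index $i$ and some $g\in G$.
\end{enumerate}
\end{thm}

In case (2) every reduced word is nontrivial for \emph{all} nonzero values of its parameters, and not just for generic ones. The next corollary contains Theorem~\ref{thm:AZ}, as well as the conjecture in characteristic zero.

\begin{cor}\label{cor:main}
Let $G$ be as in Theorem~\ref{thm:main}. Then either two $\Ga$-subgroups of $G$ generate $\SL_2(\kk)$, $\PGL_2(\kk)$ or $\Ga*\Ga$, or $G$ is a unipotent algebraic group of derived length at most $\dim X$.
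\end{cor}

The method also applies to arbitrary algebraic subgroups. Let $\SAut(X)$ be the group generated by all $\Ga$-subgroups of $\Aut(X)$. The following theorem covers the affine spaces $\A^n$ with $n\ge2$ and the Gizatullin surfaces.

\begin{thm}\label{thm:flex}
Let $X$ be an affine variety of dimension at least $2$ on which $\SAut(X)$ has an open orbit. Then for any algebraic subgroups $H_1,H_2\subset\Aut(X)$ there is $g\in\SAut(X)$ such that $\langle H_1,\,gH_2g^{-1}\rangle=H_1*gH_2g^{-1}$.
\end{thm}

We show that a word is nontrivial by bounding its degree from below. Section~\ref{sec:deg} lists the properties of degrees which are needed and derives free products from them. Degrees with these properties come from two sources: norms on a simple Lie algebra over a function field (Section~\ref{sec:lin}), and intersection numbers on the fibers of an invariant fibration (Section~\ref{sec:rel}). The main geometric step is a lower bound of B\'ezout type, Lemma~\ref{lem:Bezout}. In Sections~\ref{sec:hom} and~\ref{sec:gen} we show that one of the two constructions is available whenever $G$ is not algebraic. Theorem~\ref{thm:flex} is proved in Section~\ref{sec:flex}.

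Several ideas are borrowed. Inequality (D2) below and its geometric proof are modeled on Xie's recursive inequalities~\cite{Xie24}. Lemma~\ref{lem:aval} is a form of the avalanche principle for matrix products~\cite{GS01,DK16}. The use of a bounded set of elements to reach general position goes back to~\cite{AMS95}, and the integer $r$ of Section~\ref{sec:deg} imitates the index of a linear semigroup~\cite{GM89}. For related transversality questions in linear groups see~\cite{Tom85,JTT25}. The case division in Section~\ref{sec:hom} is suggested by the structure theory of transitive Lie algebras~\cite{Gui68}, although we do not use that theory.

Theorem~\ref{thm:main} is false in every positive characteristic, see Example~\ref{exa:p}. The group in this example contains free subgroups, and we make no claim about the conjecture of~\cite{AZ23} in positive characteristic.

\section{Preliminaries}\label{sec:prelim}

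\subsection{Algebraicity and intersection numbers}
We will use the following two results.

\begin{thm}[{Kraft--Zaidenberg~\cite[Theorems~A and~C]{KZ24}}]\label{thm:KZ}
Let $X$ be an affine variety. A subgroup of $\Aut(X)$ generated by connected algebraic subgroups is an affine algebraic group if their Lie algebras generate a finite-dimensional Lie algebra of vector fields. A unipotent algebraic subgroup of $\Aut(X)$ has derived length at most $\dim X$.
\end{thm}

\begin{thm}\label{thm:KT}
For nef divisors on a projective variety of dimension $n$ the following hold.
\begin{enumerate}
\item[(a)] \textup{(Khovanskii--Teissier, see~\cite[\S1.6]{Laz04})} The sequence $(A^j\cdot B^{n-j})$, $0\le j\le n$, is log-concave.
\item[(b)] \textup{(Jiang--Li~\cite[Theorem~3.5]{JL23})} One has
\[(A^n)\,(B_1\cdots B_j\cdot C_1\cdots C_{n-j})\le\binom nj\,(B_1\cdots B_j\cdot A^{n-j})\,(A^j\cdot C_1\cdots C_{n-j}).\]
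\end{enumerate}
\end{thm}

\subsection{Varieties with several $\Ga$-actions}
A \emph{marked group} is a group $\Gamma$ together with homomorphisms $u_1,\ldots,u_s\colon(\kk,+)\to\Gamma$. A \emph{family} in $\Gamma$ is a map $\kk^m\to\Gamma$, $t\mapsto h_t$, which is a product of constant factors and of factors $u_i(\varphi(t))$ with $\varphi$ a polynomial. A \emph{word family} is a family of the form $u_{i_1}(t_1)\cdots u_{i_m}(t_m)$. Products and inverses of families are families.

The basic example is the free product $\Phi$ of $s$ copies of $(\kk,+)$. Any finitely many families in $\Phi$ take their values in a single word family. Being generated by divisible groups, $\Phi$ acts trivially on any finite set.

A \emph{$\Phi$-variety} is a variety $X$ with $s$ regular, possibly trivial, actions of $\Ga$. Let $\p_1,\ldots,\p_s$ be the corresponding vector fields, and let $\fg=\fg(X)$ be the Lie algebra they generate. The space of global vector fields is a rational module for each of the actions. So $\ad\p_i$ is locally nilpotent, and $u_i(t)$ acts as $\exp(-t\ad\p_i)$. It follows that $\fg$ is spanned by the $\Phi$-conjugates of the $\p_i$, and that the ideals of $\fg$ are its $\Phi$-stable subspaces.

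The next lemma is standard, cf.~\cite[\S1]{AFKKZ13}.

\begin{lem}\label{lem:orb}
Let $Z$ be a $\Phi$-variety and $z\in Z$.
\begin{enumerate}
\item[(a)] The orbit $\Phi z$ is a smooth locally closed subvariety, and is the image of $z$ under one word family. Its tangent space at $z$ consists of the values at $z$ of the fields in $\fg(Z)$.
\item[(b)] Let $X$ be a $\Phi$-variety such that $\p_i\mapsto\p_i$ defines a homomorphism $\fg(X)\to\fg(Z)$. Let $\fv\subset\fg(X)$ be a finite-dimensional subspace whose image vanishes at $z$. Then there are a family $h_t$, $t\in\A^m$, with $h_0=1$, and a smooth affine locally closed subvariety $T\ni0$ of $\A^m$, such that $h_tz=z$ for $t\in T$ and every field in $\fv$ is the derivative of $h_t$ at $0$ along a vector tangent to $T$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The closures of the images of $z$ under word families are irreducible and form a directed system. So there is a largest one, and it is $\Phi$-stable. One of these images contains a dense open subset of it. The orbit is the union of the translates of this subset, and finitely many translates suffice. This gives the first assertions. By generic smoothness, the resulting map $\A^m\to\Phi z$ has surjective differential at some point. The image of this differential is spanned by values of conjugates of the $\p_i$. Hence $\fg(Z)$ spans the tangent space of the orbit at one point, and so at every point.

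(b) Choose conjugates $u'_1,\ldots,u'_m$ of the $u_i$ whose vector fields span a subspace which contains $\fv$ and maps onto $T_z(\Phi z)$. Put $h_t=u'_1(t_1)\cdots u'_m(t_m)$. The map $\A^m\to\Phi z$, $t\mapsto h_tz$, is smooth at $0$. Take for $T$ a small neighborhood of $0$ in its fiber.
\end{proof}

For statements close to part (c) of the following lemma see~\cite{KZ24,Bel26}.

\begin{lem}\label{lem:PBW}
Let $\fn$ be an ideal of finite codimension in $\fg=\fg(X)$.
\begin{enumerate}
\item[(a)] The $\fg$-module $\fn$ is finitely generated.
\item[(b)] A subquotient of the $\fg$-module $\fg$ or $\fg\otimes\fg$ which is killed by $\fn$ is a union of finite-dimensional submodules.
\item[(c)] If $\fn$ is solvable, then $\dim\fg<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because $\fg$ is finitely generated and $\fg/\fn$ is finitely presented. The algebra $\fg/\fn$ has a basis of images of conjugates of the $\p_i$, and these act locally nilpotently. So (b) follows from the Poincar\'e--Birkhoff--Witt theorem. By (a) and (b), $\fn/[\fn,\fn]$ is finite-dimensional, and (c) follows by induction on the derived length.
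\end{proof}

\section{Degree systems and free products}\label{sec:deg}

In this section $\Gamma$ is any marked group. We call a real function $\varphi$ on a topological space \emph{semicontinuous} if all the sets $\{\varphi\ge c\}$ are open. Varieties carry the Zariski topology.

\begin{defi}\label{def:deg}
A \emph{degree system} on $\Gamma$ is a sequence of positive functions $d_0,\ldots,d_n$ on $\Gamma$ with the following properties, where $d=d_1$ and $C\ge1$ is a constant.
\begin{enumerate}
\item[(D1)] One has $d_0=d_n=1$, $d_{j-1}d_{j+1}\le d_j^2$, $d(g^{-1})=d_{n-1}(g)$ and $d_j(fg)\le Cd_j(f)d_j(g)$.
\item[(D2)] For $0<j<n$ and all $e,f,g\in\Gamma$,
\[d_j(fg)\,d(ge)\le C\big(d_j(f)\,d_{j+1}(g)\,d(e)+d_{j-1}(f)\,d_j(g)\,d(fge)\big).\]
\item[(D3)] For every family $h_t$ the function $t\mapsto d(h_t)$ is bounded and semicontinuous.
\item[(D4)] The function $d$ is unbounded.
\end{enumerate}
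An element $\sigma\in\Gamma$ is \emph{transverse} if there are $\eps>0$ and a word family $h_t$ such that for any $f,g\in\Gamma$ one has
\[d(f\,h_t^{-1}\sigma h_t\,g)\ge\eps\,d(f)\,d(g)\quad\text{for some }t.\]
\end{defi}

We fix a degree system, and let $\Gamma_u$ be the normal subgroup generated by the images of the $u_i$. The aim of this section is the following criterion.

\begin{prop}\label{prop:free}
Let $\Sigma$ be a nonempty Noetherian topological space parameterizing transverse elements of $\Gamma$. Assume that $\sigma\mapsto d(a^{-1}\sigma a)$ is bounded and semicontinuous on $\Sigma$ for every $a\in\Gamma$. Then there are $a\in\Gamma$ and $g\in\Gamma_u$ such that $d(a^{-1}wa)>1$ for all words
\begin{equation}\label{eq:word}
w=\sigma_1\,g\sigma_2g^{-1}\cdots\sigma_{2m-1}\,g\sigma_{2m}g^{-1},\qquad m\ge1,\quad\sigma_i\in\Sigma.
\end{equation}
\end{prop}

We need some notation and two lemmas. By (D1) we have $1\le d_j\le d^j$, and multiplication by an element of bounded degree changes each $d_j$ by a bounded factor. Let $r\ge1$ be the largest integer for which
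\[c_*=\inf_\Gamma\, d_r/d^r>0.\]
By (D4), $r<n$. The function $\kappa=d_{r+1}/d^{r+1}$ satisfies $d^{-r-1}\le\kappa\le1$ and $\inf\kappa=0$.

For $R\ge1$ we call a triple $(f,c,g)$ in $\Gamma$ an \emph{$R$-junction} if
\[d(c^{\pm1})\le R\quad\text{and}\quad d(fcg)\ge d(f)d(g)/R.\]
Put $K(R)=C^{r+2}R^{2r}/c_*$ and $\eta(R)=(2K(R))^{-r-2}$.

\begin{lem}\label{lem:aval}
Let $w=p_mc_{m-1}p_{m-1}\cdots c_1p_1c_0$ with $m\ge1$, and let $R_0,\ldots,R_m\ge1$. Assume that $d(c_0^{\pm1})\le R_0$, that $(p_{i+1},c_i,p_i)$ is an $R_i$-junction for $0<i<m$, and that
\[\kappa(p_i)\le\eta(\max\{R_{i-1},R_i\})\quad\text{for all }i.\]
Then $d(w)>1$.
\end{lem}

\begin{proof}
Put $w_0=1$ and $w_i=p_ic_{i-1}w_{i-1}$. Let $x_0=1$, $x_i=d(w_i)$, $D_i=d(p_i)$ and $K_i=K(R_i)$. For $0<i<m$ apply (D2) with $j=r$ to
\[f=p_{i+1}c_i,\qquad g=p_i,\qquad e=c_{i-1}w_{i-1}.\]
Here $d_r(fg)\ge c_*(D_iD_{i+1}/R_i)^r$, $d(f)\le CR_iD_{i+1}$ and $d(e)\le CR_{i-1}x_{i-1}$. Using $d_j\le d^j$ we get
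\[x_i\le K_i\big(\kappa(p_i)R_{i-1}D_ix_{i-1}+x_{i+1}/D_{i+1}\big).\]
In terms of $q_i=x_i/(D_ix_{i-1})$ this reads
\[q_{i+1}\ge 1/K_i-\kappa(p_i)R_{i-1}/q_i.\]

We claim that $q_i\ge1/(2K_{i-1})$. This holds for $i=1$, since $q_1\ge1/(CR_0)$. Assume it for $i$, and let $K=\max\{K_{i-1},K_i\}$. Then
\[\kappa(p_i)R_{i-1}/q_i\le(2K)^{-3}\cdot2K^2\le1/(2K_i),\]
which gives the claim for $i+1$. Finally, $D_i\ge\kappa(p_i)^{-1/(r+1)}>2K_{i-1}$. Hence $x_i=q_iD_ix_{i-1}>x_{i-1}$ for all $i$.
\end{proof}

\begin{lem}\label{lem:pos}
Let $\sigma$ be transverse.
\begin{enumerate}
\item[(a)] There are $R\ge1$ and a family $\Theta$ with values in $\Gamma_u$, containing $1$, such that for any $f,g\in\Gamma$ the triples $(f,\theta^{\pm1},g)$ are $R$-junctions for a general member $\theta$ of $\Theta$.
\item[(b)] For any conjugate $\sigma'$ of $\sigma$ there is $R'\ge1$ such that $(p^{-1},\sigma',p)$ is an $R'$-junction for some elements $p$ with $\kappa(p)$ and $\kappa(p^{-1})$ arbitrarily small.
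\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $h_t$ be as in Definition~\ref{def:deg}. Put $c_t=h_t^{-1}\sigma h_t$ and $\theta_{t,t'}=c_tc_{t'}^{-1}\in\Gamma_u$. These elements have bounded degrees. For given $f,g,t'$ and a suitable $t$,
\[d(f\theta_{t,t'}g)\ge\eps\,d(f)\,d(c_{t'}^{-1}g)\ge\eps'd(f)d(g),\]
where $\eps'>0$ is a constant. By (D3), the inequality $d(f\theta_{t,t'}g)\ge\eps'd(f)d(g)$ then holds for general $(t,t')$. It remains to note that $\theta_{t,t'}^{-1}=\theta_{t',t}$.

(b) Take $q$ with $\kappa(q)$ small, and put $p_0=q\theta q^{-1}$ for a general $\theta\in\Theta$. Then
\[d(p_0^{\pm1})\ge d(q)d(q^{-1})/R,\qquad d_{r+1}(p_0^{\pm1})\le C^2R^{r+1}d_{r+1}(q)\,d_{r+1}(q^{-1}).\]
So $\kappa(p_0^{\pm1})\le C^2R^{2r+2}\kappa(q)$. Choose $t$ with $d(p_0^{-1}c_tp_0)\ge\eps\,d(p_0^{-1})d(p_0)$. If $\sigma'=a^{-1}\sigma a$, then $p=a^{-1}h_tp_0$ is as required, because the degree of $a^{-1}h_t$ is bounded independently of $q$.
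\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Fix $\Theta$ and $R$ as in Lemma~\ref{lem:pos}(a). Starting with $a_0=1$ and $\Sigma_0=\Sigma$, we construct elements $a_j=a_{j-1}\theta_jp_j$, numbers $R_j\ge R$ and closed subsets $\Sigma_j\subsetneq\Sigma_{j-1}$.

Suppose that $\Sigma_{j-1}\ne\emptyset$. Pick $\sigma\in\Sigma_{j-1}$ and put $\sigma'=a_{j-1}^{-1}\sigma a_{j-1}$. Choose $R_j$ larger than $R$, than the constant $R'$ attached to $\sigma'$, and than the degrees of all elements
\[(\theta^{-1}a_{j-1}^{-1}\tau a_{j-1}\theta)^{\pm1},\qquad\tau\in\Sigma,\quad\theta\in\Theta.\]
By Lemma~\ref{lem:pos}(b) there is $p_j$ such that $\kappa(p_j^{\pm1})\le\eta(R_j)$ and $(p_j^{-1},\sigma',p_j)$ is an $R_j$-junction. Now take a general $\theta_j\in\Theta$, and put
\[c_j(\tau)=\theta_j^{-1}a_{j-1}^{-1}\tau a_{j-1}\theta_j.\]
Since $1\in\Theta$, the triple $(p_j^{-1},c_j(\sigma),p_j)$ is an $R_j$-junction by (D3). For $j>1$ the triples $(p_{j-1},\theta_j,p_j)$ and $(p_j^{-1},\theta_j^{-1},p_{j-1}^{-1})$ are $R$-junctions. Let $\Sigma_j$ be the set of $\tau\in\Sigma_{j-1}$ for which $(p_j^{-1},c_j(\tau),p_j)$ is not an $R_j$-junction. It is closed and does not contain $\sigma$.

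As $\Sigma$ is Noetherian, $\Sigma_l=\emptyset$ for some $l$. Put $a=a_l$. For $\tau\in\Sigma_{j-1}\setminus\Sigma_j$ we write
\begin{equation}\label{eq:block}
a^{-1}\tau a=p_l^{-1}\theta_l^{-1}\cdots\theta_{j+1}^{-1}p_j^{-1}\;c_j(\tau)\;p_j\theta_{j+1}\cdots\theta_lp_l.
\end{equation}
Choose $\theta\in\Theta$ such that $(p_l,\theta^{\pm1},p_l^{-1})$ are $R$-junctions, and put $g=a\theta a^{-1}$. For $w$ as in~\eqref{eq:word}, the element $a^{-1}wa$ is a product of blocks~\eqref{eq:block}, followed alternately by $\theta$ and $\theta^{-1}$. In this product each factor $p_i^{\pm1}$ takes part only in $R$-junctions and $R_i$-junctions. So Lemma~\ref{lem:aval} applies.
\end{proof}

\begin{defi}\label{def:adapt}
A degree system on $\Phi$ is \emph{adapted} to a $\Phi$-variety $X$ if
\begin{itemize}
\item for some $i$ all the elements $u_i(t)$, $t\neq0$, are transverse, and
\item every element acting trivially on $X$ has a positive power of degree $1$.
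\end{itemize}
\end{defi}

In the following sections we construct an adapted degree system whenever $\dim\fg(X)=\infty$.

\section{The case of a semilinear action}\label{sec:lin}

Let $\fs$ be a Lie algebra over a field $K\supset\kk$. A \emph{semilinear action} of $\Phi$ on $\fs$ consists of an action on $K$ by $\kk$-automorphisms and a compatible action on $\fs$ by semilinear maps which preserve the bracket.

\begin{prop}\label{prop:lin}
Let $X$ be a $\Phi$-variety with $\dim\fg=\infty$, and let $\fn\subset\fg$ be an ideal of finite codimension. Assume that $\fn$ is a $\kk$-subalgebra of a finite-dimensional Lie algebra $\fs=K\fn$ over a finitely generated extension $K$ of $\kk$, and that the $\Phi$-action on $\fn$ extends to a semilinear action on $\fs$. Then there is a degree system adapted to $X$.
\end{prop}

We first modify $K$ and $\fs$.

\begin{lem}\label{lem:red}
Under these assumptions there are a field $K\supset\kk$, an absolutely simple Lie $K$-algebra $\fs$ with a semilinear $\Phi$-action, and an equivariant homomorphism $\fn\to\fs$ whose image $\fm$ spans $\fs$, with the following properties.
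\begin{enumerate}
\item[(i)] The field $K$ is generated by a finite-dimensional $\Phi$-stable subspace $B_0$, which is a subquotient of $\fg\otimes\fg$ killed by $\fn$.
\item[(ii)] For some $\Phi$-invariant discrete absolute value on $K$, trivial on $\kk$, the orbit of some element of $\fm$ is unbounded.
\end{enumerate}
\end{lem}

\begin{proof}
The intersection of $\fn$ with the radical of $\fs$ is a solvable ideal of $\fg$. By Lemma~\ref{lem:PBW}(c) it has infinite codimension. So $\fn$ has an infinite-dimensional image $\fm$ in a simple quotient of $\fs$. There are finitely many simple quotients, hence $\Phi$ acts on each of them. We replace $\fs$ by this quotient and $K$ by its centroid, which is a finite extension of $K$. Now $\fs$ is absolutely simple.

Let $\beta$ be the Killing form, and let $B\subset K$ be the $\kk$-span of $\beta(\fm,\fm)$. Choose a basis $\xi_1,\ldots,\xi_n$ of $\fs$ in $\fm$. The coordinates of $\xi\in\fm$ in the $\beta$-dual basis are $\beta(\xi,\xi_j)\in B$. Hence $\kk(B)\fm$ is a $\kk(B)$-form of $\fs$, and we may assume that $K=\kk(B)$. This field is still finitely generated. The $\Phi$-module $B$ is a quotient of $\fm\otimes\fm$. Thus it is a $\fg$-module, and $\fn$ kills it by the invariance of $\beta$. Lemma~\ref{lem:PBW}(b) now gives (i).

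Let $Y$ be the normalization of the projective closure of $\Spec\kk[B_0]\subset B_0^*$. It is a $\Phi$-variety with function field $K$. Every function in $B$ lies in a finite-dimensional $\Phi$-stable space, so its polar prime divisors are $\Phi$-stable. By Lemma~\ref{lem:PBW}(a) there is a finite-dimensional subspace $E\subset\fm$ which generates the $\Phi$-module $\fm$. We enlarge $E$ so that it contains all the $u_i(t)\xi_j$.

For a prime divisor $D\subset Y$ put $\Lambda_D=\bigoplus_j\cO_{Y,D}\,\xi_j$. For all but finitely many $D$ we have $E\subset\Lambda_D$, and the matrix $(\beta(\xi_i,\xi_j))$ lies in $\GL_n(\cO_{Y,D})$. For such $D$ we have $\fm\subset\Lambda_D$. Indeed, if $D$ is $\Phi$-stable then so is $\Lambda_D$, and otherwise $B\subset\cO_{Y,D}$.

Since $\dim\fm=\infty$ and $Y$ is normal and projective, the coordinates of elements of $\fm$ have poles of unbounded order along one of the remaining divisors $D$. Then some function in $B$ has a pole along $D$, so $D$ is $\Phi$-stable. As $\fm$ is spanned over $\kk$ by finitely many orbits, the absolute value $2^{-\ord_D}$ satisfies (ii).
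\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
We use the data of Lemma~\ref{lem:red}. A basis $\xi_1,\ldots,\xi_n\in\fm$ of $\fs$ defines maximum norms on the exterior powers of $\fs$ and $\fs^*$. Let $d_j(g)$ be the operator norm of $g$ on $\Lambda^j\fs$. This is the largest absolute value of a $j\times j$ minor of the matrix of $g$. An element acting trivially on $X$ has degree $1$.

The determinant of this matrix has absolute value $1$, since $g$ preserves the Killing form up to an isometry of $K$. So (D1) follows from the theory of elementary divisors. For a family $h_t$, the vectors $h_t\xi_j$ are polynomials in $t$ with coefficients in $\fm$. Balls centered at $0$ in $\fs$ are $\kk$-subspaces, whence (D3). Property (D4) follows from (ii).

To prove (D2), choose a basis $j$-vector $\omega_0$ with $\|fg\omega_0\|=d_j(fg)$, and put $\omega=g\omega_0$. There is a linear form $\lambda$ on $\Lambda^j\fs$ with $|\lambda(\cdot)|\le\|f(\cdot)\|$ and $|\lambda(\omega)|=d_j(fg)$. Let $v\in\fs$. Up to signs, the contraction of $v\wedge\omega$ with $\lambda$ is the sum of $\lambda(\omega)v$ and the contraction of $\omega$ with $\lambda(v\wedge\cdot)$. Therefore
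\[d_j(fg)\,\|v\|\le d_j(f)\,d_{j+1}(g)\,\|g^{-1}v\|+d_{j-1}(f)\,d_j(g)\,\|fv\|.\]
Taking $v=ge\xi_l$ of norm $d(ge)$ gives (D2).

By (ii), some $u_i$ acts nontrivially on $\fm$. Fix $u=u_i(t)$ with $t\ne0$, and let us show that $u$ is transverse. Let $N$ be the normal subgroup of $\Phi$ acting trivially on $K$. Put $\bar\fs=\fs\otimes_K\bar K$, let $S$ be its adjoint group, and let $H$ be the Zariski closure of
\[\{(h,uhu^{-1})\mid h\in N\}\quad\text{in}\quad\Aut(\bar\fs)\times\Aut(\bar\fs).\]
By (i) and Lemma~\ref{lem:orb}(b), applied to $Z=\GL(B_0)$, every field in $\fn$ is tangent at $1$ to an algebraic family of elements of $N$. So the Lie algebra of $H$ contains $(\xi,u\xi)$ for all $\xi\in\fm$, and projects onto both copies of $\bar\fs$. As $\bar\fs$ is simple, this Lie algebra is either $\bar\fs\oplus\bar\fs$ or the graph of an automorphism. Such an automorphism agrees with $u$ on $\fm$, hence is unipotent and nontrivial. In both cases there is a unipotent $\vartheta\in S\setminus\{1\}$ such that $H$ contains $(a,\vartheta a\vartheta^{-1})$ for all $a\in S$.

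We claim that the bilinear forms
\[b_h(\lambda,v)=\lambda(h^{-1}uhu^{-1}v),\qquad h\in N,\]
have no common zero with $0\ne\lambda\in\bar\fs^*$ and $0\ne v\in\bar\fs$. At such a zero, $\lambda(a^{-1}\vartheta a\,v')=0$ for all $a\in S$, where $v'=\vartheta^{-1}v$. Let $O$ be the $S$-orbit of a long root vector. It is an irreducible cone which spans $\bar\fs$, and it lies in the closure of every nonzero nilpotent orbit~\cite[\S4.3]{CM93}. Hence $\lambda(\exp(c\ad\zeta)v')=0$ for all $\zeta\in O$ and $c\in\bar K$. Now $(\ad\zeta)^2v'$ is a fixed nonzero multiple of $\beta(\zeta,v')\zeta$. So the coefficient of $c^2$ gives $\beta(\zeta,v')\lambda(\zeta)=0$ on $O$. This is impossible, and the claim follows.

Finitely many $b_h$ already have no such common zero. By the Nullstellensatz, a power of each product of a coordinate of $\lambda$ and a coordinate of $v$ lies in the ideal they generate. By bihomogeneity,
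\[\max_h|b_h(\lambda,v)|\ge\eps\,\|\lambda\|\,\|v\|\]
for some $\eps>0$, where $h$ runs over this finite set. Given $f,g\in\Phi$, choose $\lambda\in\fs^*$ with $|\lambda(\cdot)|\le\|f(\cdot)\|$ and $\|\lambda\|=d(f)$. Take $v=ug\xi_l$, where $\|g\xi_l\|=d(g)$. We get
\[\max_hd(fh^{-1}uhg)\ge\eps\,d(f)d(g)/d(u^{-1}).\]
A finite subset of $\Phi$ lies in a word family, so $u$ is transverse.
\end{proof}

\section{Relative degrees and a B\'ezout-type lower bound}\label{sec:rel}

By a \emph{polarization} of a variety $F$ we mean a birational map of $F$ onto a closed subvariety of a projective space. It defines a nef and big divisor on every sufficiently high smooth projective model of $F$. We denote this divisor by the same letter, and compute intersection numbers on a common model.

Let a marked group $\Gamma$ act by automorphisms on smooth varieties $X$ and $Y$, where the $u_i$ act regularly. Let $\pi\colon X\to Y$ be a smooth surjective equivariant morphism with irreducible fibers $F_y$ of dimension $n\ge1$. Fix a locally closed embedding of a dense open set $X_0\subset X$ in a projective space. It gives a polarization $L$ of each fiber which meets $X_0$. If $F_y$ and $gF_y$ both meet $X_0$, put
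\[d_j(g,y)=\big((g^*L)^j\cdot L^{n-j}\big)\quad\text{on }F_y,\]
and put $d_j(g,y)=0$ otherwise.

By Bertini's theorem, $d_j(g,y)$ is the largest number of points at which $F_y\cap X_0\cap g^{-1}X_0$ meets transversally $n-j$ hyperplanes and the $g$-preimages of $j$ hyperplanes. Such points persist under deformation. So $d_j(g_t,y)$ is bounded and semicontinuous in $(t,y)$ for any algebraic family $g_t$ of automorphisms. In particular, $d_j(g,y)$ attains its maximum for general $y$. We define
\[d_j(g)=\ell^{-1}\max_yd_j(g,y),\]
where $\ell$ is the value of $(L^n)$ on a general fiber.

Let $\sigma\in\Gamma$ and $x\in X$, and let $F$ be the fiber through $x$. If $\xi\in\fg(X)$ vanishes at $x$ and at $\sigma x$, then $\xi-\sigma^{-1}_*\xi$ is tangent to $F$. We call $x$ \emph{$\sigma$-mobile} if these fields span the tangent space of $F$ at every point of a punctured neighborhood of $x$ in $F$.

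\begin{prop}\label{prop:rel}
The functions $d_j$ satisfy \textup{(D1)--(D3)}. Moreover, the following hold.
\begin{enumerate}
\item[(a)] Let a fiber $F$ meet $X_0$. If the stabilizer of $F$ has orbit closures of unbounded dimension on the powers $F^m$, then \textup{(D4)} holds, and so $n\ge2$.
\item[(b)] Let $n\ge2$. Then $\sigma\in\Gamma$ is transverse in each of the following cases:
\begin{itemize}
\item $\kk$ is uncountable and a very general point of $X$ is $\sigma$-mobile;
\item $Y$ is a point, $X_0=X$, and some point of $X$ is $\sigma$-mobile.
\end{itemize}
\end{enumerate}
\end{prop}

Part (b) rests on the next lemma. Roughly speaking, a family which fixes one point and moves all other points freely can make a hypersurface and a moving curve meet in a definite fraction of the number of points allowed by B\'ezout's theorem.

\begin{lem}\label{lem:Bezout}
Let $F$ and $F'$ be smooth varieties of dimension $n\ge2$ with polarizations $L$ and $L'$, and let $x\in F$, $x'\in F'$. Let $T$ be a smooth affine variety, and let $w\colon T\times F\to F'$ be a morphism such that all the maps $w_t$ are open embeddings. Assume that
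\begin{itemize}
\item $w_t(x)=x'$ for all $t\in T$;
\item for every $y\ne x$ the map $T\to F'$, $t\mapsto w_t(y)$, is dominant.
\end{itemize}
Then there are $\eps,\delta_0>0$ with the following property. Let $H$ be a polarization of $F$, and let $H'$ be a polarization of $F'$ which is regular at $x'$ and has degree $\delta=(H'\cdot L'^{\,n-1})\ge\delta_0$. Then for some $t\in T$
\[(w_t^*H'\cdot H^{n-1})\ge\eps\,\delta\,(L\cdot H^{n-1}).\]
\end{lem}

\begin{proof}
We may assume that $F$ is affine. The constants below do not depend on $H$ and $H'$. Let $A\subset F'$ be the strict transform of a general hyperplane section under $H'$. It is a prime divisor of $L'$-degree $\delta$, and $x'\notin A$.

Fix a finite surjective morphism $\rho\colon T\to\A^m$. Since $\Pic(\A^m\times F)=\Pic(F)$, the effective divisor $(\rho\times\mathrm{id})_*w^*A$ on $\A^m\times F$ has an equation
\[Q(z,y)=\sum_\alpha Q_\alpha(y)z^\alpha,\]
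where the $Q_\alpha$ are sections of a line bundle on $F$. The zero set of $Q(\cdot,y)$ is the image under $\rho$ of $\{t\mid w_t(y)\in A\}$. It is a proper subset of $\A^m$ for every $y$, and is empty for $y=x$. So the $Q_\alpha$ span a linear system $\mathcal R$ without base points on $F$, and $Q(\cdot,x)$ is a nonzero constant.

\smallskip
\emph{Step 1. There is a constant $C_1$ such that $\ord_xQ_\alpha\ge|\alpha|/C_1$ for all $\alpha$.}

Let $\mathbb K$ be the field of Puiseux series over $\kk$ in a variable $\tau$. For a large enough integer $C_1$ the following holds.
\begin{itemize}
\item[$(\dagger)$] Let $t\in T(\mathbb K)$ and $y\in F(\kk[[\tau]])$. If the coordinates of $\rho(t)$ have order $\ge-1$ and $y\equiv x\bmod\tau^{C_1}$, then $w(t,y)$ specializes to $x'$.
\end{itemize}
Indeed, take an affine neighborhood $V'$ of $x'$ and generators $\psi_i$ of $\cO(V')$ vanishing at $x'$. There is $\varphi\in\cO(T\times F)$ which equals $1$ on $T\times\{x\}$ and vanishes outside $w^{-1}(V')$. Write $\psi_i\circ w=\psi_i'/\varphi^l$. The finitely many functions $\varphi-1$ and $\psi_i'$ lie in $\cO(T)\otimes I_x$, where $I_x$ is the ideal of $x$. Each function on $T$ is integral over $\kk[z]$, so its order at the points $t$ in question is bounded below. For large $C_1$ the functions $\varphi-1$ and $\psi_i'$ therefore have positive order at $(t,y)$. This proves $(\dagger)$.

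Trivialize the line bundle near $x$, and view the $Q_\alpha$ as power series in local parameters at $x$. Suppose that $C_1\ord_xQ_\alpha<|\alpha|=j$ for some $\alpha$. For general $a\in\kk^m$ and $b\in\kk^n$ consider the polynomial
\[Q(\lambda a,\tau^{C_1}b)\in\kk[[\tau]][\lambda].\]
Its constant term is a unit, and its coefficient of $\lambda^j$ has order less than $j$. If all its roots had order $\le-1$, this coefficient would have order $\ge j$. So some root $\lambda\in\mathbb K$ has order $>-1$. By the definition of $Q$, there is $t\in T(\mathbb K)$ with $\rho(t)=\lambda a$ and $w(t,\tau^{C_1}b)\in A(\mathbb K)$. Since $x'\notin A$, this contradicts $(\dagger)$.

\smallskip
\emph{Step 2. There are constants $\delta_0$ and $C_2$ such that $\deg Q(\cdot,y)\ge\delta/C_2$ for all $y\neq x$, provided that $\delta\ge\delta_0$.}

Let $\bar F'\subset\PP^N$ be the image of $L'$, and identify a dense open subset $F_0'\subset F'$ with its image in $\bar F'$. Since the hyperplane is general, $A$ meets $F'_0$. For $y\ne x$ let $W_y\subset\PP^m\times\PP^N$ be the closure of
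\[\{(\rho(t),w_t(y))\mid t\in T,\ w_t(y)\in F_0'\},\]
and let $Z_y\subsetneq\bar F'$ be the closure of the complement of $F_0'\cap w(T\times\{y\})$. These sets vary in constructible families. So their degrees are bounded independently of $y$, where for $W_y$ we use the Segre embedding.

Let $\delta_0$ exceed the degrees of all the $Z_y$. The closure $\bar A\subset\bar F'$ is an irreducible hypersurface of degree $\delta$, so it is not contained in $Z_y$. Hence some component of $\{t\mid w_t(y)\in A\}$ dominates $A$. It gives a component of the intersection of $W_y$ with the hypersurface $Q(\cdot,y)=0$, and this component projects onto $\bar A$. Projection does not increase the degree. By B\'ezout's theorem, $\delta\le C_2\deg Q(\cdot,y)$.

\smallskip
\emph{Step 3. Conclusion.}

Choose a smooth projective completion of $F$ on which $\mathcal R$ extends to a linear system without base points, and let $M$ be its class. Consider the subsystem spanned by the $Q_\alpha$ with $|\alpha|\ge\delta/C_2$. By Step~2 it has no base point in $F\setminus\{x\}$. By Step~1 its members have multiplicity at least $\delta/(C_1C_2)$ at $x$. So $x$ is an isolated intersection point of $n$ general members. As $M$ is globally generated, we obtain from~\cite[\S\S12.2, 12.4]{Ful98} that
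\begin{equation}\label{eq:vol}
(M^n)\ge(\delta/C_1C_2)^n.
\end{equation}

Pass to a model on which $L$ and $H$ are also defined. For general $z$, the divisor of $Q(z,\cdot)$ on $F$ is $\sum_{\rho(t)=z}w_t^*A$. The sections $Q(z,\cdot)$ span $\mathcal R$. So for general $z$ the corresponding member of $|M|$ contains none of the finitely many boundary or exceptional divisors. It is thus the sum of the strict transforms of the $w_t^*A$. Consequently,
\begin{equation}\label{eq:sum}
(M\cdot J^{n-1})\le\sum_{\rho(t)=z}(w_t^*H'\cdot J^{n-1})\qquad\text{for }J=L\text{ and }J=H.
\end{equation}
By Theorem~\ref{thm:KT}(b), $(w_t^*H'\cdot L^{n-1})\le n\delta\,(w_t^*L'\cdot L^{n-1})$, and the last factor is bounded on $T$. Hence $(M\cdot L^{n-1})\le C_3\delta$. Theorem~\ref{thm:KT}(a) then gives $(M^{n-1}\cdot L)\le(C_3\delta)^{n-1}$. By Theorem~\ref{thm:KT}(b) again,
\[(M^n)\,(L\cdot H^{n-1})\le n\,(L\cdot M^{n-1})\,(M\cdot H^{n-1}).\]
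Together with~\eqref{eq:vol} this yields $(M\cdot H^{n-1})\ge\eps'\delta\,(L\cdot H^{n-1})$ for a constant $\eps'>0$. The lemma follows from~\eqref{eq:sum}, with $\eps=\eps'/\deg\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rel}]
Property (D1) follows from Theorem~\ref{thm:KT} on a general fiber, and (D3) follows from the semicontinuity of $d_1(g_t,y)$.

For (D2) we work on a general fiber, and divide all intersection numbers by $\ell$. Put
\[A=e^*L,\quad H=(ge)^*L,\quad B=(fge)^*L,\qquad a=\frac{d_{j+1}(g)}{d_j(g)},\quad b=\frac{d_{j-1}(f)}{d_j(f)},\]
and $M=aA+bB$. Then $(M^n)\ge a^{n-j}b^jd_j(fg)$. By Theorem~\ref{thm:KT}(b),
\[(B^i\cdot A^{n-1-i}\cdot H)\le2^nd_i(f)\,d_{i+1}(g).\]
By log-concavity, both $b^id_i(f)$ and $a^{n-i}d_i(g)$ are maximal at $i=j$. Expanding $M^{n-1}$ we find
\[(M^{n-1}\cdot H)\le4^na^{n-j}b^jd_j(f)\,d_j(g).\]
Now the inequality $(M^n)(H\cdot L^{n-1})\le n(H\cdot M^{n-1})(M\cdot L^{n-1})$ gives
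\[d_j(fg)\,d(ge)\le n4^nd_j(f)\,d_j(g)\,\big(a\,d(e)+b\,d(fge)\big),\]
which is (D2).

(a) If $d$ is bounded, then so are all the $d_j(g,y)$. The automorphisms of $F$ induced by its stabilizer then have graphs of bounded degree, parameterized by points of finitely many Chow varieties. This bounds the dimensions of the orbit closures in $F^m$ independently of $m$.

(b) Let $x$ be $\sigma$-mobile with $x,\sigma x\in X_0$. Let $F$ be the fiber through $x$, and put $F'=\sigma F$. By Noetherianity, a finite-dimensional space $\fv$ of fields $\xi$ suffices in the definition of mobility. Lemma~\ref{lem:orb}(b), applied to $(x,\sigma x)\in X\times X$, gives elements $h_t$, $t\in T$, of a word family which fix $x$ and $\sigma x$. The maps $w_t=h_t^{-1}\sigma h_t$ send $(F,x)$ to $(F',\sigma x)$. For $y\in F$, the derivative of $t\mapsto w_t(y)$ at $0$ in the direction corresponding to $\xi\in\fv$ is
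\[d\sigma\big((\xi-\sigma_*^{-1}\xi)(y)\big).\]
So Lemma~\ref{lem:Bezout} applies to a neighborhood of $x$ in $F$.

The constants $\eps,\delta_0$ and the word family depend on $x$, but can be chosen from a countable list. In the first case of (b) they are therefore the same for all $x$ in some Zariski dense set. Given $f,g\in\Gamma$, choose $x$ in this set such that $f\sigma x$ and $g^{-1}x$ lie in $X_0$ and
\[d_1(f,\pi(\sigma x))=\ell\,d(f),\qquad d_1(g,\pi(g^{-1}x))=\ell\,d(g).\]
In the second case the given point $x$ has these properties for all $f,g$.

If $\ell\,d(f)\ge\delta_0$, apply Lemma~\ref{lem:Bezout} to $H'=f^*L$ and $H=(g^{-1})^*L$. For some $t$ we get
\[\ell\,d(fw_tg)\ge(w_t^*H'\cdot H^{n-1})\ge\eps\,\ell^2d(f)\,d(g).\]
If $\ell\,d(f)<\delta_0$, then (D1) bounds $d(f\sigma g)/(d(f)d(g))$ below by a positive constant. Thus $\sigma$ is transverse.
\end{proof}

\section{The case of a homogeneous variety}\label{sec:hom}

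In this section $\kk$ is uncountable, and $X$ is a $\Phi$-variety on which $\Phi$ acts transitively.

\begin{prop}\label{prop:hom}
If $\dim\fg(X)=\infty$, then there is a degree system adapted to $X$.
\end{prop}

The proof uses three lemmas. For a nonempty finite set $S\subset X$ and $m\ge1$, let $\fg_S^m\subset\fg$ consist of the fields which vanish to order at least $m$ at each point of $S$. This subspace has finite codimension, and
\begin{equation}\label{eq:br}
[\fg,\fg_S^{m+1}]\subset\fg_S^m.
\end{equation}
The algebra $\fg_x^1$ and the stabilizer $\Phi_x$ of a point $x$ act on $T_xX$. The $\Phi_x$-stable subspaces of $T_xX$ correspond to the $\Phi$-stable subbundles of the tangent bundle $T_X$.

\begin{lem}\label{lem:cover}
After $X$ is replaced by a homogeneous equivariant finite \'etale cover, every $\fg_x^1$-stable subspace of $T_xX$ is $\Phi_x$-stable.
\end{lem}

\begin{proof}
Let $P$ be an orbit of $\Phi$ in the frame bundle of $X$. By Lemma~\ref{lem:orb}(a), $P\to X$ is a principal bundle under an algebraic group $H$. This group is identified with the image of $\Phi_x$ in $\GL(T_xX)$, and its Lie algebra is the image of $\fg_x^1$. On the cover $P/H^0$ the linear isotropy group is the connected group $H^0$.
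\end{proof}

We call a $\Phi$-stable subbundle $\cE\subset T_X$ a \emph{fibration} if it has an integral subvariety, that is, a smooth locally closed subvariety $Z$ with $T_zZ=\cE_z$ for all $z\in Z$. The closures of the integral subvarieties are the \emph{leaves} of $\cE$. Let $\fn_\cE$ be the ideal of all fields in $\fg$ which are sections of $\cE$.

\begin{lem}\label{lem:quot}
The leaves of a fibration $\cE$ are the fibers of a smooth equivariant morphism onto a homogeneous $\Phi$-variety $X/\cE$. One has $\fg(X/\cE)=\fg/\fn_\cE$.
\end{lem}

\begin{proof}
The local sections of $\cE$ are tangent to every leaf. Hence they are tangent to its singular locus and to the intersection of two leaves. A nonempty closed set to which they are tangent has dimension at least the rank of $\cE$. So the leaves are smooth and disjoint, and by homogeneity they cover $X$.

By Lemma~\ref{lem:orb}(a), the relation of lying on the same leaf is a constructible subset of $X\times X$. It is $\Phi$-stable, and has smooth closed fibers over $X$. So it is closed and smooth over a dense open subset of $X$, and by homogeneity over all of $X$. The quotient by this relation is a smooth separated algebraic space~\cite[Corollary~6.3]{Art74}, and the $\Ga$-actions descend to it. This space is homogeneous and has a dense open subscheme. Hence it is a variety. The last assertion is clear.
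\end{proof}

In the next lemma we assume the conclusion of Lemma~\ref{lem:cover}, together with the following condition.
\begin{itemize}
\item[$(*)$] One has $\dim X>0$, and for every nonzero fibration $\cE$ the ideal $\fn_\cE$ has finite codimension in $\fg$ and restricts to an infinite-dimensional space of vector fields on each leaf.
\end{itemize}
The bundle $T_X$ is a fibration, so there is a nonzero fibration $\cF$ of minimal rank. We say that a point $y$ \emph{depends} on $S$ if for some $m$ all the fields in $\fg_S^m$ vanish at $y$. Put
\[D^m=\{(x,y)\in X\times X\mid\fg_x^m(y)=0\}.\]
This set is $\Phi$-stable. It is closed, because the codimension of $\fg_x^m$ is the same for all $x$.

\begin{lem}\label{lem:dep}
Under these assumptions the following hold.
\begin{enumerate}
\item[(a)] If $y$ does not depend on $S$, then $\fg_S^m\subset\fn_\cF$ and $\fg_S^m(y)=\cF_y$ for all large $m$.
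\item[(b)] If $y$ depends neither on $S$ nor on $S'$, then it does not depend on $S\cup S'$.
\item[(c)] Both projections $D^m\to X$ have finite fibers.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The space $\fg(X/\cF)$ is finite-dimensional, so its nonzero members have bounded order at any given point. Hence $\fg_S^m\subset\fn_\cF$ for large $m$. The subspaces $\fg_S^m(y)$ thus decrease to a nonzero subspace $E\subset\cF_y$. By~\eqref{eq:br}, $E$ is stable under $\fg_y^1$. So it extends to a $\Phi$-stable subbundle $\cE\subset\cF$.

Fix $m$ with $\fg_S^m(y)=E$. Choose an $(m-1)$-jet of a coordinate system at each point of $S$. This gives a point $z$ of a $\Phi$-variety whose isotropy algebra is $\fg_S^m$. The orbit $\Phi_zy$ is a fiber of $\Phi(z,y)\to\Phi z$. By Lemma~\ref{lem:orb}(a), it is smooth and locally closed with tangent space $E$ at $y$. By homogeneity its components are integral subvarieties of $\cE$. Thus $\cE$ is a fibration, and $\cE=\cF$ by minimality.

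(b) Let $F$ be the leaf of $\cF$ through $y$. By $(*)$ there is $\zeta\in\fn_\cF$ such that $\zeta|_F$ vanishes at $y$ to a finite order $l\ge2$. If a field on $F$ has order $j\ge1$ at $y$, then its bracket with a suitable member of any system of fields spanning $T_yF$ has order $j-1$. Let $m$ be large. Using (a), bracket $\zeta$ successively with $l-1$ suitable fields from $\fg_S^{m+l}$, and then with one from $\fg_{S'}^{m+l}$. The result does not vanish at $y$, and it lies in $\fg_{S\cup S'}^m$ by~\eqref{eq:br}.

(c) By homogeneity, all fibers of both projections have dimension $\dim D^m-\dim X$. The sets $D^m$ increase with $m$. Choose $m$ for which this dimension takes its largest value $e$, and suppose that $e>0$. Write $D_x^m=\{y\mid(x,y)\in D^m\}$.

Let $y\in D_x^m$. By~\eqref{eq:br}, the iterated brackets of a field in $\fg_x^{m+j}$ with at most $j$ fields in $\fg$ vanish at $y$. Since $\fg$ spans $T_yX$, it follows that $\fg_x^{m+j}\subset\fg_y^{1+j}$. In particular,
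\begin{equation}\label{eq:trans}
D_y^m\subset D_x^{2m}\quad\text{for all }y\in D_x^m.
\end{equation}

Let $Z_y$ be the union of the $e$-dimensional components of $D_y^m$. The condition $Z_y=Z_{y'}$ defines a constructible $\Phi$-stable equivalence relation on $X$. Each class is homogeneous under its stabilizer, hence is smooth and locally closed. So the tangent spaces of the classes form a fibration $\cE$. For $z\in Z_y$ the class of $y$ lies in $\{y'\mid(y',z)\in D^m\}$. Thus the classes have dimension at most $e$.

Let $Z$ be an $e$-dimensional component of $D_x^m$. By~\eqref{eq:trans}, for $y\in Z$ the set $Z_y$ is a union of components of $D_x^{2m}$. Hence finitely many classes cover $Z$. It follows that $\cE$ has rank $e$, and that $Z$ is one of its leaves. But $\fg_x^m$ has finite codimension in $\fg$ and vanishes on $Z$. This contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hom}]
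We use induction on $\dim X$, which is positive. An element acting trivially on $X$ acts with finite order on an equivariant finite \'etale cover. So we may assume the conclusion of Lemma~\ref{lem:cover}.

Let $\cE$ be a nonzero fibration. If $\dim\fg(X/\cE)=\infty$, then by induction there is a degree system adapted to $X/\cE$, and it is also adapted to $X$. Otherwise $\fn_\cE$ has finite codimension. Suppose that its restriction to one leaf, and hence to every leaf, is finite-dimensional. Put $K=\kk(X/\cE)$. Fields in $\fn_\cE$ which are linearly independent over $K$ have linearly independent restrictions to a general leaf. So $K\fn_\cE$ is a finite-dimensional Lie $K$-algebra of derivations of $\kk(X)$, and Proposition~\ref{prop:lin} applies.

We may thus assume $(*)$. Consider the relative degrees of Section~\ref{sec:rel} for $\pi\colon X\to X/\cF$. Let $x\in X_0$, and let $F$ be the fiber through $x$. By $(*)$, the restriction of $\fg_x^1$ to $F$ is infinite-dimensional. Its evaluation at suitable tuples of points of $F$ then has arbitrarily large rank. By Lemma~\ref{lem:orb}(a), $\Phi_x$ has orbits of unbounded dimension on the powers of $F$. By Proposition~\ref{prop:rel}(a) we have a degree system, and $n\ge2$. Elements acting trivially on $X$ have degree $1$.

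The finitely generated infinite-dimensional algebra $\fg$ is not abelian, so some $\p_i$ is not central. Fix $u=u_i(t)$ with $t\ne0$. The closed sets
\[Z_m=\{y\in X\mid(uy,y)\in D^m\}\]
are proper. Indeed, otherwise the graph of $u^{-1}$ is a component of $D^m$ by Lemma~\ref{lem:dep}(c), and so is $\Phi$-stable. Then $u$ commutes with the action of $\Phi$, and $\p_i$ is central.

We claim that every $x\notin\bigcup_mZ_m$ is $u$-mobile. Let $F$ be the fiber through $x$. Let $W\subset F$ be the closed set where the fields $\xi-u_*^{-1}\xi$, with $\xi$ vanishing at $x$ and $ux$, fail to span the tangent space of $F$. Suppose that $W$ contains an irreducible curve through $x$. By Lemma~\ref{lem:dep}(c) and the choice of $x$, a very general point $y$ of this curve depends on none of the points $x$, $ux$, $uy$. By Lemma~\ref{lem:dep}(a) and (b), every vector in $T_yF$ is the value $\xi(y)$ of a field $\xi\in\fg$ vanishing at these three points. For such a field $(\xi-u_*^{-1}\xi)(y)=\xi(y)$. So $y\notin W$, a contradiction.

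Thus $x$ is isolated in $W$, as claimed. By Proposition~\ref{prop:rel}(b), $u$ is transverse.
\end{proof}

\section{The general case}\label{sec:gen}

The following form of the main theorem does not require $X$ to be affine.

\begin{thm}\label{thm:gen}
Let $X$ be a variety, and let $G\subset\Aut(X)$ be generated by $\Ga$-subgroups $U_1,\ldots,U_s$. Assume that their vector fields generate an infinite-dimensional Lie algebra $\fg$. Then $\langle U_i,\,gU_ig^{-1}\rangle=U_i*gU_ig^{-1}$ for some $i$ and some $g\in G$.
\end{thm}

\begin{proof}
We first find a degree system adapted to $X$. Let $\Omega$ be an uncountable algebraically closed field containing $\kk(X)$, and let $\Phi_\Omega\supset\Phi$ be the free product of $s$ copies of $(\Omega,+)$. Let $O\subset X_\Omega$ be the $\Phi_\Omega$-orbit of the generic point of $X$, viewed as a point of $X(\Omega)$. The restriction map $\fg\to\fg(O)$ is injective, and its image spans $\fg(O)$ over $\Omega$.

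Suppose that $\dim_\Omega\fg(O)<\infty$. Choose a basis of $\fg(O)$ in $\fg$. Let $K\subset\Omega$ be generated over $\kk$ by the structure constants and by the coordinates of the $\p_i$. The $K$-span of the basis is a Lie algebra which contains $\fg$, and $\Phi$ acts on it $K$-linearly. So Proposition~\ref{prop:lin} applies with $\fn=\fg$.

Otherwise, Proposition~\ref{prop:hom} gives a degree system on $\Phi_\Omega$ adapted to $O$. Its restriction to $\Phi$ satisfies (D1)--(D3). Word families are defined over $\kk$, and $\kk^m$ is dense in $\Omega^m$. So by semicontinuity the restriction retains (D4) and the transversality of the elements $u_i(t)$, $t\in\kk\setminus\{0\}$. An element acting trivially on $X$ acts trivially on $O$. Hence the restriction is adapted to $X$.

Now apply Proposition~\ref{prop:free} to $\Sigma=\{u_i(t)\mid t\ne0\}$, with $i$ as in Definition~\ref{def:adapt}. If a word $w$ of the form~\eqref{eq:word} acted trivially on $X$, then some positive power of $a^{-1}wa$ would have degree $1$. This is impossible, since the positive powers of $w$ are again of the form~\eqref{eq:word}. Every nontrivial element of $U_i*gU_ig^{-1}$ is conjugate to such a word or to a nontrivial element of a factor. Therefore this free product acts faithfully on $X$.
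\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
If $\dim\fg<\infty$, then (1) holds by Theorem~\ref{thm:KZ}. Otherwise (2) holds by Theorem~\ref{thm:gen}. If both held, the alternating words would give injective morphisms $(\A^1\setminus\{0\})^m\to G$ for all $m$, which is absurd.

If $G$ is algebraic, then it is connected and has no nontrivial character. So its Levi subgroup is semisimple. If the latter is nontrivial, two opposite root subgroups generate $\SL_2(\kk)$ or $\PGL_2(\kk)$. Otherwise $G$ is unipotent, and Theorem~\ref{thm:KZ} bounds its derived length.
\end{proof}

The assumption on the characteristic cannot be dropped.

\begin{exa}\label{exa:p}
Over an algebraically closed field of characteristic $p>0$, let $G\subset\Aut(\A^3)$ be generated by the $\Ga$-subgroups
\begin{align*}
U&=\{(x,y,z)\mapsto(x+(t^p-t)y^2,\ y,\ z+t)\},\\
V&=\{(x,y,z)\mapsto(x,\ y+(t^p-t)x^2,\ z+t)\}.
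\end{align*}
The values $t\in\mathbb F_p$ give a subgroup $Z\subset U\cap V$ of order $p$, which is central in $G$. The groups $U/Z$ and $V/Z$ act on the $(x,y)$-plane, where a reduced word of length $l$ has degree $2^l$. Hence $G/Z=(U/Z)*(V/Z)$, and $G$ is not algebraic.

A $\Ga$-subgroup of $G$ has bounded degree, so its image in $G/Z$ has bounded length. By~\cite[Ch.~I, Theorem~8]{Ser80} this image is conjugate into a factor. Thus every $\Ga$-subgroup of $G$ is conjugate to $U$ or $V$, and contains $Z$. No two of them generate their free product.
\end{exa}

\begin{rems}
1. In case (2) of Theorem~\ref{thm:main}, any nontrivial $v\in gU_ig^{-1}$ satisfies $\langle U_i,v\rangle\cong\Ga*\mathbb Z$. The subgroups $v^jU_iv^{-j}$, $j\in\mathbb Z$, then generate a free product of infinitely many copies of $\Ga$.

2. Let $X$ be affine, and let $G\subset\Aut(X)$ be generated by an arbitrary collection of $\Ga$-subgroups. By Theorem~\ref{thm:main}, either $G$ is a directed union of algebraic subgroups, or two of its $\Ga$-subgroups generate $\Ga*\Ga$.

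3. Theorem~\ref{thm:gen} does not extend to birational actions. The maps $(x,y)\mapsto(x+t,y)$ and $(x,y)\mapsto(x,y+t/x)$ generate an infinite-dimensional metabelian group~\cite[\S3]{AZ23}.
\end{rems}

\section{Algebraic subgroups and flexible varieties}\label{sec:flex}

When the action is highly transitive, mobility can be checked directly, and it holds for every nontrivial automorphism.

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
We may assume that $H_1$ and $H_2$ are nontrivial. The open orbit $O$ is smooth, quasi-affine and stable under $\Gamma=\Aut(X)$. By~\cite[Theorem~2.2]{AFKKZ13}, $\SAut(X)$ acts $m$-transitively on $O$ for all $m$. In particular, it is transitive on the variety of quadruples of distinct points of $O$. As in Lemma~\ref{lem:orb}(a), the vector fields of $\Ga$-subgroups span all tangent spaces of this variety. By Noetherianity finitely many $\Ga$-subgroups suffice, and we use them to mark $\Gamma$. Then $\Gamma_u\subset\SAut(X)$.

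Consider the degrees of Section~\ref{sec:rel} for the morphism from $O$ to a point, with $X_0=O$. By Proposition~\ref{prop:rel}(a) they form a degree system. Let $\sigma\in\Gamma\setminus\{1\}$, and choose $x\in O$ with $\sigma x\ne x$. For $y$ in a punctured neighborhood of $x$, the points $x,\sigma x,y,\sigma y$ are distinct. So there are fields in $\fg$ which vanish at $x$, $\sigma x$ and $\sigma y$ and take any prescribed value at $y$. Hence $x$ is $\sigma$-mobile, and $\sigma$ is transverse by Proposition~\ref{prop:rel}(b).

The degree is bounded and semicontinuous on every algebraic family of automorphisms. So Proposition~\ref{prop:free} applies to the disjoint union of $H_1\setminus\{1\}$ and $H_2\setminus\{1\}$. Since $d(1)=1$, it gives $g\in\SAut(X)$ for which all the words~\eqref{eq:word} are nontrivial. Therefore $H_1$ and $gH_2g^{-1}$ generate their free product.
\end{proof}

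\end{document}
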